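\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newcommand{\X}{\mathcal X}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sc}{\mathbb S}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\N}{\mathcal N}
\newcommand{\ls}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title{\bf The Carleson--Hunt Theorem on Non-homogeneous Metric Measure Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(\X,d,\mu)$ be a separable metric space with an upper doubling measure.
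We prove that if the maximal truncation of a Calder\'on--Zygmund operator is
bounded on $L^p(\mu)$ for all $p\in(1,\infty)$, then so is its maximal modulation
by any admissible family of phases. Neither the measure nor the metric is
assumed to be doubling, and the oscillatory integrals of the phases need only
decay faster than every power of the logarithm. In the settings of Nazarov,
Treil and Volberg and of Hyt\"onen, Liu, Yang and Yang, the theorem applies to
every Calder\'on--Zygmund operator bounded on $L^2(\mu)$. As an application, we
obtain the polynomial Carleson theorem for upper doubling measures that are
superpositions of Lipschitz graphs. For standard kernels, these results remove
the doubling hypotheses from the metric Carleson theorem of Becker, van Doorn,
Jamneshan, Srivastava and Thiele. The proof uses no earlier case of
Carleson's theorem.
\end{abstract}

\section{Introduction}\label{s1}

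The theory of singular integrals was carried from Euclidean spaces to metric
spaces by Coifman and Weiss \cite{cw}, under the \emph{doubling condition}
\begin{equation}\label{1.1}
\mu(B(x,2r))\le C\mu(B(x,r)),\qquad x\in\X,\ r>0,
\end{equation}
where $B(x,r)\equiv\{y\in\X:d(x,y)<r\}$. Much of it is now known to survive
without \eqref{1.1}. Nazarov, Treil and Volberg \cite{ntv} worked on a separable
metric space with $\mu(B(x,r))\le C_0r^\kappa$. They showed that the
$L^2(\mu)$ boundedness of a Calder\'on--Zygmund operator $T$ implies the
$L^p(\mu)$ boundedness of its maximal truncation $T^\sharp$ for all
$p\in(1,\infty)$. Hyt\"onen \cite{h} united the two kinds of measures in the class
of upper doubling measures, and Hyt\"onen, Liu, Yang and Yang \cite{hlyy}
extended the theorem of \cite{ntv} to this class, on geometrically doubling
spaces.

In the classical theory there is a much deeper maximal theorem, in which the
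supremum is taken over modulations as well as truncations. For the Hilbert
transform and linear phases it is the theorem of Carleson \cite{c} and Hunt
\cite{hu}, which gives the almost everywhere convergence of Fourier series.
Sj\"olin \cite{s} treated singular integrals in $\R^k$. Polynomial phases without
linear terms were treated by Stein and Wainger \cite{sw}, and general polynomial
phases by Lie \cite{l} and Zorin-Kranich \cite{zk}. Becker, van Doorn, Jamneshan,
Srivastava and Thiele \cite{b} then gave axioms for a family of phases on a
metric space, and proved a Carleson theorem for such families under \eqref{1.1}.

The purpose of this paper is to prove the Carleson--Hunt theorem without
\eqref{1.1}. We first fix the setting, starting with the measures of \cite{h}.

\begin{defn}\label{d1.1}
A Borel measure $\mu$ on a separable metric space $(\X,d)$ is \emph{upper
doubling} if there are a constant $C_\lambda\ge1$ and a function
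$\lambda:\X\times(0,\infty)\to(0,\infty)$, non-decreasing in the second variable,
such that for all $r>0$ and all $x,y\in\X$ with $d(x,y)\le r$,
\begin{equation}\label{1.2}
\mu(B(x,r))\le\lambda(x,r)\le C_\lambda\lambda(x,r/2),\qquad
\lambda(x,r)\le C_\lambda\lambda(y,r).
\end{equation}
\end{defn}

The last inequality is the usual normalization of $\lambda$; see
\cite[Remark 1.1]{hlyy}.

\begin{defn}\label{d1.2}
A function $K$ on $\{(x,y)\in\X\times\X:x\ne y\}$ is a \emph{standard kernel} if,
for some $C>0$ and $\tau\in(0,1]$, we have $|K(x,y)|\le C/\lambda(x,d(x,y))$ and,
whenever $d(x,y)\ge2d(x,x')$,
\[
|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|
\le\Big[\frac{d(x,x')}{d(x,y)}\Big]^\tau\frac{C}{\lambda(x,d(x,y))}.
\]
Let $L^\infty_b(\mu)$ be the space of bounded functions with bounded support.
A \emph{Calder\'on--Zygmund operator} with kernel $K$ is a linear operator $T$
such that $Tf(x)=\int K(x,y)f(y)\,d\mu(y)$ for $f\in L^\infty_b(\mu)$ and
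$x\notin\supp f$. The \emph{maximal truncation}, which depends only on $K$, is
\[
T^\sharp f(x)\equiv\sup_{r>0}\Big|\int_{d(x,y)>r}K(x,y)f(y)\,d\mu(y)\Big|.
\]
\end{defn}

Our conditions on the phases are a weakened form of those in \cite{b}.

\begin{defn}\label{d1.3}
A non-empty set $\Theta$ of real continuous functions on $\X$ is
\emph{admissible} if there are pseudometrics $\rho_{x,r}$ on $\Theta$, for
$x\in\X$ and $r>0$, and a constant $A=2^D$, with $D$ a positive integer, such
that the following hold for all $\theta,\vartheta\in\Theta$.
\begin{itemize}
\item[(P1)] If $y\in B(x,r)$, then
$|(\theta-\vartheta)(y)-(\theta-\vartheta)(x)|\le\rho_{x,r}(\theta,\vartheta)$.
\item[(P2)] If $d(x,y)+r\le R$, then $\rho_{x,r}\le\rho_{y,R}$. Moreover,
$\rho_{x,2r}\le A\rho_{x,r}$ and $2\rho_{x,r}\le\rho_{x,Ar}$.
\item[(P3)] For each $\gamma>0$ there is a constant $C(\gamma)$ such that, for
all $x$ and $r$ and every Lipschitz function $\varphi$ vanishing outside $B(x,r)$,
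\[
\Big|\int e^{i(\theta-\vartheta)}\varphi\,d\mu\Big|
\le C(\gamma)\,\lambda(x,r)\,
\frac{\sup|\varphi|+r\operatorname{Lip}\varphi}
{[\log_2(2+\rho_{x,r}(\theta,\vartheta))]^{\gamma}}.
\]
\end{itemize}
The \emph{Carleson operator} associated with $K$ and $\Theta$ is
\[
T^\sharp_\Theta f(x)\equiv\sup_{\theta\in\Theta}\,\sup_{r>0}
\Big|\int_{d(x,y)>r}K(x,y)e^{i\theta(y)}f(y)\,d\mu(y)\Big|.
\]
\end{defn}

\begin{rem}\label{r1.1}
(i) The model case is Lebesgue measure on $\R$, with the phases $\xi y$ and
$\rho_{x,r}(\xi,\xi')=r|\xi-\xi'|$.

(ii) Replacing $\rho_{x,r}$ by $\sup_{r'<r}\rho_{x,r'}$ preserves (P1)--(P3) and
makes $x\mapsto\rho_{x,r}(\theta,\vartheta)$ lower semicontinuous. We therefore
assume that this function is Borel measurable.
\end{rem}

Here is our main result. Boundedness on $L^p(\mu)$ always refers to an
inequality for all $f\in L^\infty_b(\mu)$.

\begin{thm}\label{t1.1}
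Let $\mu$ be an upper doubling measure on a separable metric space, let $K$ be a
standard kernel, and let $\Theta$ be admissible. Then the following are
equivalent:
\begin{itemize}
\item[\rm(i)] $T^\sharp$ is bounded on $L^p(\mu)$ for all $p\in(1,\infty)$;
\item[\rm(ii)] $T^\sharp_\Theta$ is bounded on $L^p(\mu)$ for all $p\in(1,\infty)$.
\end{itemize}
The bounds in {\rm(ii)} depend only on $p$, on the bounds in {\rm(i)}, and on the
constants in Definitions \ref{d1.1}--\ref{d1.3}.
\end{thm}

Recall that a metric space is \emph{geometrically doubling} if every ball can be
covered by a bounded number of balls of half its radius.

\begin{cor}\label{c1.1}
Let $\mu$ be upper doubling. Assume either that $\lambda(x,r)=C_0r^\kappa$ with
$\kappa>0$, or that $\X$ is geometrically doubling and $\mu(\{x\})=0$ for all $x$.
If $T$ is a Calder\'on--Zygmund operator bounded on $L^2(\mu)$, then
$T^\sharp_\Theta$ is bounded on $L^p(\mu)$ for every admissible $\Theta$ and every
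$p\in(1,\infty)$.
\end{cor}

To give examples, let $\pi:\X\to\R^k$ be $1$-Lipschitz. We call $\mu$ a
\emph{superposition of Lipschitz graphs} over $\R^k$ if
\[
\int\varphi\,d\mu=\int_\Omega\int_{\R^k}\varphi(\Gamma_\omega(z))\,dz\,d\omega
\qquad\text{for all Borel }\varphi\ge0.
\]
Here $\Omega$ is a $\sigma$-finite measure space,
$(\omega,z)\mapsto\Gamma_\omega(z)$ is measurable, and the maps
$\Gamma_\omega:\R^k\to\X$ are uniformly Lipschitz and satisfy
$\pi(\Gamma_\omega(z))=z$. The product of Lebesgue measure on $\R^k$ with any
$\sigma$-finite Borel measure on a separable metric space is of this form.

\begin{cor}\label{c1.2}
Let $\mu$ be an upper doubling superposition of Lipschitz graphs over $\R^k$, and
let $m\ge1$. Then
$\Theta\equiv\{P\circ\pi:P\text{ a real polynomial of degree at most }m\}$ is
admissible. Hence, under {\rm(i)} of Theorem \ref{t1.1}, or under the hypotheses
of Corollary \ref{c1.1}, the polynomial Carleson operator
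\[
\sup_{\deg P\le m}\,\sup_{r>0}
\Big|\int_{d(x,y)>r}K(x,y)e^{iP(\pi(y))}f(y)\,d\mu(y)\Big|
\]
is bounded on $L^p(\mu)$ for all $p\in(1,\infty)$.
\end{cor}

For Lebesgue measure on $\X=\R^k$, Corollary \ref{c1.2} is the theorem of Lie and
Zorin-Kranich, which contains the Carleson--Hunt theorem. Non-doubling examples
are given in Remark \ref{r5.1}.

The closest earlier result is that of \cite{b}. It assumes \eqref{1.1}, hence
also geometric doubling of $\X$. It further assumes that the spaces
$(\Theta,\rho_{x,r})$ are geometrically doubling and that the integrals in (P3)
decay like a power of $\rho_{x,r}$. Theorem \ref{t1.1} needs none of these
conditions. On the other hand, \cite{b} allows kernels that are regular in only
one variable, and we do not consider these. We also prove no endpoint estimate
near $L^1(\mu)$, and we do not determine the weakest possible decay in (P3).
Condition (P3) cannot simply be omitted; see Remark \ref{r5.2}.

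The paper is organized as follows. Section \ref{s2} contains preliminary lemmas,
among them a Cotlar inequality for adjoints of linearized truncations. The proof
of Theorem \ref{t1.1} follows the plan of Fefferman \cite{f}, as do \cite{l,zk,b}.
The operator is sorted by density and split into trees and a few remaining
scales, and different trees are almost orthogonal.

Without \eqref{1.1}, the usual notion of density does not serve this plan. A small
fraction of the mass may break away from the rest at each of very many scales,
so a tree can occupy most of a ball although each of its tiles has small density.
In Section \ref{s3} we replace density by a stopping time. Each point spreads its
mass over a ball at the scale where it stops, and it stops when it meets too much
spread mass with nearby phase. This rule is circular, and we solve it by a fixed
point theorem. In Section \ref{s4} we separate the trees by random sampling and
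finish the proof. No dyadic cubes are used, either in $\X$ or in $\Theta$.
The corollaries are proved in Section \ref{s5}.

We end with some conventions. We write $\|f\|_q$ for the norm in $L^q(\mu)$,
$q'\equiv q/(q-1)$, and $tB\equiv B(x,tr)$ if $B=B(x,r)$. Integers are called
\emph{scales}, and $[a,b]$ denotes an interval of integers when $a$ and $b$ are
scales. For a scale $s$ we put
\[
B_x^s\equiv B(x,2^s),\qquad \rho_x^s\equiv\rho_{x,2^s}.
\]
The notation $f\ls g$ means $f\le Cg$. The constant may depend on the quantities
listed in Theorem \ref{t1.1}, on Lebesgue exponents, and on the parameters $\gamma$
and $\eps$ below, but on nothing else.

\section{Preliminaries}\label{s2}

In Sections \ref{s2}--\ref{s4} we assume (i) of Theorem \ref{t1.1}. Since $\X$ is
separable, $\mu(\X\setminus\supp\mu)=0$, the spaces $L^q(\mu)$ with $q<\infty$ are
separable, and disjoint families of balls are countable. Let
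\[
\M f(x)\equiv\sup_{B\ni x}\frac1{\mu(5B)}\int_B|f|\,d\mu,
\]
with the convention $0/0=0$. By the $5r$-covering lemma, $\M$ is of weak type
$(1,1)$, and so it is bounded on $L^q(\mu)$ for $1<q\le\infty$. By \eqref{1.2},
\begin{equation}\label{2.1}
\frac1{\lambda(x,2^s)}\int_{B_x^{s+1}}|f|\,d\mu\ls\M f(z),\qquad z\in B_x^{s+1}.
\end{equation}

Let $\eta(t)\equiv\min\{1,(2-2t)_+\}$, and put
\[
K_s(x,y)\equiv K(x,y)\big[\eta(2^{-s}d(x,y))-\eta(2^{1-s}d(x,y))\big],\qquad
K_sf(x)\equiv\int K_s(x,y)f(y)\,d\mu(y).
\]
Then $K_s(x,y)=0$ unless $2^{s-2}<d(x,y)<2^s$. For all $x,y,y'\in\X$,
\begin{gather}
|K_s(x,y)|+|K_s(y,x)|\ls\frac{1_{B_x^s}(y)}{\lambda(x,2^s)},\label{2.2}\\
|K_s(x,y)-K_s(x,y')|+|K_s(y,x)-K_s(y',x)|
\ls\frac{[2^{-s}d(y,y')]^\tau}{\lambda(x,2^s)}.\label{2.3}
\end{gather}
For $f\in L^\infty_b(\mu)$ we have
\begin{equation}\label{2.4}
\Big|\sum_{s=a}^bK_sf\Big|\le2T^\sharp f,\qquad
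T^\sharp f\le\sup_{a\le b}\Big|\sum_{s=a}^bK_sf\Big|+C\M f.
\end{equation}
The first inequality holds because the sum telescopes and $1-\eta$ is an average
of functions $1_{(r,\infty)}$. The second follows from \eqref{2.1}.

As is customary in non-homogeneous analysis (see \cite{ntv,t,h}), we single out
doubling balls. Let $\beta\equiv(2C_\lambda)^6$. A scale $s$ is \emph{doubling} for
$x$ if $\mu(B_x^{s+6})\le\beta\mu(B_x^s)$.

\begin{lem}\label{l2.1}
Let $x\in\supp\mu$ and $s\in\Z$. There is a smallest scale $s^*=s^*(x)\ge s$
which is doubling for $x$, and
\begin{equation}\label{2.5}
\int\big(|K_s(x,y)|+|K_s(y,x)|\big)|f(y)|\,d\mu(y)\ls2^{s-s^*}\M f(x).
\end{equation}
\end{lem}

\begin{proof}
If none of $t,t+6,\dots,t+6(j-1)$ is doubling for $x$, then
\[
0<\mu(B_x^t)\le\beta^{-j}\lambda(x,2^{t+6j})\le2^{-6j}\lambda(x,2^t).
\]
This cannot hold for all $j$, so $s^*$ exists. Take $t=s+3$, and let $j\ge0$ be
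the smallest integer with $t+6j\ge s^*$. We obtain
$\mu(5B_x^s)\ls2^{s-s^*}\lambda(x,2^s)$, and \eqref{2.5} follows from \eqref{2.2}.
\end{proof}

Next we extend (P3) to H\"older functions.

\begin{lem}\label{l2.2}
Let $\varphi$ vanish outside $B_x^s$ and satisfy $|\varphi|\le1$ and
$|\varphi(y)-\varphi(y')|\le[2^{-s}d(y,y')]^\tau$ for all $y,y'\in\X$. Then, for
all $\gamma>0$ and $\theta,\vartheta\in\Theta$,
\[
\Big|\int e^{i(\theta-\vartheta)}\varphi\,d\mu\Big|
\ls\lambda(x,2^s)\,[\log_2(2+\rho_x^s(\theta,\vartheta))]^{-\gamma}.
\]
\end{lem}

\begin{proof}
We may assume $\varphi\ge0$. Let
$L\equiv[\log_2(2+\rho_x^s(\theta,\vartheta))]^{\gamma/\tau}$ and
\[
\varphi_L(y)\equiv\inf_{z\in\X}\big[\varphi(z)+L2^{-s}d(y,z)\big].
\]
Then $0\le\varphi_L\le\varphi$, $\operatorname{Lip}\varphi_L\le L2^{-s}$, and
$\varphi-\varphi_L\le\sup_{t\ge0}[\min\{1,t^\tau\}-Lt]\le L^{-\tau}$.
Estimate the integral of $\varphi-\varphi_L$ by $L^{-\tau}\lambda(x,2^s)$, and apply
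(P3) to $\varphi_L$ with the exponent $\gamma+\gamma/\tau$.
\end{proof}

A \emph{family of scales} $I$ assigns to each $x\in\X$ a subset $I(x)$ of a fixed
finite set of scales, in such a way that the sets $\{x:s\in I(x)\}$ are Borel and
bounded. It is a \emph{family of intervals} if each $I(x)$ is an interval or is
empty. Put
\[
S_If(x)\equiv\sum_{s\in I(x)}K_sf(x).
\]
The kernel of $S_I$ is bounded and has bounded support. For a family of intervals,
\eqref{2.4} and our assumption on $T^\sharp$ give
\begin{equation}\label{2.6}
\|S_If\|_q+\|S_I^*f\|_q\ls\|f\|_q,\qquad1<q<\infty.
\end{equation}
The following lemma is proved in the same way as the Cotlar inequalities in
\cite{ntv} and \cite[Lemma 3.1]{hlyy}.

\begin{lem}\label{l2.3}
Let $I$ be a family of intervals and let $g\in L^2(\mu)$. Put
\[
\phi_s(y)\equiv\int_{\{z:\,s\in I(z)\}}\overline{K_s(z,y)}\,g(z)\,d\mu(z),\qquad
\Psi_s\equiv\sum_{t\ge s}\phi_t.
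\]
There is a function $H$ with $\|H\|_2\ls\|g\|_2$ such that, for all
$x\in\supp\mu$, $s\in\Z$ and $y,y'\in B_x^s$,
\[
|\Psi_s(y)|\le H(x),\qquad|\Psi_s(y)-\Psi_s(y')|\le[2^{-s}d(y,y')]^\tau H(x).
\]
\end{lem}

\begin{proof}
By \eqref{2.3} and \eqref{2.1}, for $y,y'\in B_x^s$,
\begin{equation}\label{2.7}
|\Psi_s(y)-\Psi_s(y')|
\ls\sum_{t\ge s}\frac{[2^{-t}d(y,y')]^\tau}{\lambda(x,2^t)}\int_{B_x^{t+1}}|g|\,d\mu
\ls[2^{-s}d(y,y')]^\tau\M g(x).
\end{equation}
So it is enough to bound $|\Psi_s(x)|$. Let $B\equiv B_x^{s^*}$. By \eqref{2.5},
$|\Psi_s(x)-\Psi_{s^*}(x)|\ls\M g(x)$. By \eqref{2.7} at the scale $s^*$,
$|\Psi_{s^*}(x)-\Psi_{s^*}(y)|\ls\M g(x)$ for $y\in B$. On $B$ we have
\[
\Psi_{s^*}=S_I^*g-S_{I'}^*(g1_{2B}),\qquad
\text{where }I'(z)\equiv\{t\in I(z):t<s^*(x)\}.
\]
Average over $B$, and use \eqref{2.6} for $I'$ with $q=3/2$. Since
$\mu(10B)\le\beta\mu(B)$, we get
\[
|\Psi_s(x)|\ls\M g(x)+\M(S_I^*g)(x)+\big[\M(|g|^{3/2})(x)\big]^{2/3}.
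\]
Let $H$ be a large multiple of the right-hand side.
\end{proof}

\section{Proof of Theorem \ref{t1.1}, Part I}\label{s3}

In this section we construct the stopping time and derive two estimates from it.
Until the final step of the proof, the following data are fixed:
\begin{itemize}
\item a bounded Borel set $G\subset\supp\mu$ with $\mu(G)>0$;
\item a measurable map $x\mapsto\theta_x$ from $G$ to a finite subset of $\Theta$;
\item a finite interval of scales $\Sc$ and a family of intervals $J$, empty
outside $G$, such that $s\in\Sc$ and $s^*(x)\in\Sc$ whenever $s\in J(x)$.
\end{itemize}
Let $\D(x)$ be the set of scales in $\Sc$ that are doubling for $x$. For a family
of scales $I$ with $I(x)\subset J(x)$, define
\[
L_If(x)\equiv\sum_{s\in I(x)}\int K_s(x,y)e^{i\theta_x(y)}f(y)\,d\mu(y).
\]
Put $C_1\equiv1+A^2$. By (P2),
\begin{equation}\label{3.1}
\rho_x^s\le A^2\rho_z^t\qquad\text{if }s\le t\text{ and }B_x^s\cap B_z^t\ne\emptyset.
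\end{equation}

\begin{thm}\label{t3.1}
Let $\delta>0$ and $\Delta\ge1$. There are a Borel function $h$ on $G$, with
$h(x)\in\D(x)\cup\{-\infty\}$, and a countable set $\U\subset\{h>-\infty\}$ with the
following properties. For $u\in\U$ write $B_u\equiv B_u^{h(u)}$.
\begin{itemize}
\item[\rm(i)] Let $B$ be a ball of radius $r$ and let $\theta\in\Theta$. Let $W$
be the set of $x\in G\cap B$ for which some $s\in\D(x)$ satisfies
\[
s>h(x),\qquad2^s\le r,\qquad\rho_x^s(\theta_x,\theta)\le\Delta.
\]
Then $\mu(W)\le4\delta\mu(2B)$.
\item[\rm(ii)] If $h(x)>-\infty$, then some $u\in\U$ satisfies
\[
h(u)\ge h(x),\qquad x\in2B_u,\qquad\rho_x^{h(x)}(\theta_x,\theta_u)\le C_1^2\Delta.
\]
\item[\rm(iii)] The function $\N\equiv\sum_{u\in\U}1_{8B_u}$ satisfies
$\|\N\|_1\le\beta^2\delta^{-1}\mu(G)$, and $\|\N\|_q\ls\delta^{-1}\mu(G)^{1/q}$ for
$1<q<\infty$.
\end{itemize}
\end{thm}

\begin{proof}
\emph{Step 1: the fixed point.} Let $\mathcal A$ be the set of all
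$\alpha=(\alpha_s)_{s\in\Sc}$ in $L^2(G,\mu)^{\Sc}$ such that, almost everywhere,
\[
\alpha_s\ge0,\qquad\sum_s\alpha_s\le1,\qquad\alpha_s(x)=0\ \text{ if }s\notin\D(x).
\]
This set is non-empty, convex and weakly compact, and its weak topology is
metrizable. One may think of $\alpha_s(x)$ as the fraction of the mass at $x$ that
is spread over $B_x^s$. For $x\in G$ and $s\in\Sc$, put
\[
Q_x^s\equiv\{z\in G:\rho_x^s(\theta_x,\theta_z)\le C_1\Delta\},\qquad
\Lambda_s(x)\equiv\sum_{t\in\Sc,\,t\ge s}\int_{Q_x^s}\alpha_t(z)\,
\frac{\mu(B_x^s\cap B_z^t)}{\mu(B_x^s)\,\mu(B_z^t)}\,d\mu(z).
\]
For $s\in\D(x)$, put
\[
w_s(x)\equiv\min\Big\{\eta\Big(\frac{\Lambda_t(x)}{2\delta}\Big):t\in\D(x),\ t\ge s\Big\},
\qquad\alpha'_s(x)\equiv w_s(x)-w_{s^-}(x).
\]
Here $s^-$ is the largest element of $\D(x)$ below $s$, and $w_{s^-}(x)\equiv0$ if
there is none. For $s\notin\D(x)$, put $\alpha'_s(x)\equiv0$. Then
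$\alpha'\in\mathcal A$, and $\sum_{t\le s}\alpha'_t(x)=w_s(x)$ for $s\in\D(x)$.

For fixed $x$ and $s$, the quotient in the definition of $\Lambda_s(x)$ is at most
$1/\mu(B_x^s)$. Hence $\Lambda_s(x)$ is a bounded linear functional of $\alpha$.
If a sequence converges weakly in $\mathcal A$, its images under
$\alpha\mapsto\alpha'$ therefore converge pointwise and boundedly, and so in norm,
to the image of the limit. By the Schauder--Tychonoff theorem, a continuous map of
a non-empty compact convex subset of a Hausdorff locally convex space into itself
has a fixed point. We fix such a point $\alpha$, and choose its representative so
that $\alpha=\alpha'$ everywhere on $G$. Define
\[
h(x)\equiv\max\{s\in\D(x):\Lambda_s(x)>\delta\},\qquad\max\emptyset\equiv-\infty.
\]
Since $\eta=1$ on $[0,1/2]$ and $\eta=0$ on $[1,\infty)$, we have
\begin{gather}
\Lambda_s(x)\le2\delta\qquad\text{if }\alpha_s(x)>0,\label{3.2}\\
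\sum_{t\le s}\alpha_t(x)=1\qquad\text{if }s\in\D(x)\text{ and }s>h(x).\label{3.3}
\end{gather}

\emph{Step 2: proof of} (i). We use an $L^2$ argument of the kind found in
\cite{cf}. Let $x\in W$, and let $s$ be as in the definition of $W$. By \eqref{3.3},
$\sum_t\alpha_t(x)=1$, and $\alpha_t(x)>0$ only if $t\le s$. For such $t$ we have
$B_x^t\subset2B$ and $\rho_x^t(\theta_x,\theta)\le\Delta$. Thus the function
\[
F(y)\equiv\sum_t\int_W\alpha_t(x)\frac{1_{B_x^t}(y)}{\mu(B_x^t)}\,d\mu(x)
\]
vanishes outside $2B$ and has integral $\mu(W)$.

Suppose now that $x,z\in W$, $s\le t$, $\alpha_s(x)\alpha_t(z)>0$ and
$B_x^s\cap B_z^t\ne\emptyset$. By \eqref{3.1},
\[
\rho_x^s(\theta_x,\theta_z)\le\rho_x^s(\theta_x,\theta)+A^2\rho_z^t(\theta,\theta_z)
\le C_1\Delta,
\]
so that $z\in Q_x^s$. Expanding the square and using symmetry and \eqref{3.2}, we get
\[
\int F^2\,d\mu\le2\sum_s\int_W\alpha_s(x)\Lambda_s(x)\,d\mu(x)\le4\delta\mu(W).
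\]
By the Cauchy--Schwarz inequality, $\mu(W)^2\le4\delta\mu(W)\mu(2B)$. This is (i).

\emph{Step 3: proof of} (ii) \emph{and} (iii). Define a finite measure on
$G\times\X$ by
\[
d\nu(z,y)\equiv\sum_t\alpha_t(z)\frac{1_{B_z^t}(y)}{\mu(B_z^t)}\,d\mu(z)\,d\mu(y).
\]
If $h(x)=s>-\infty$, put $R_x\equiv Q_x^s\times B_x^s$. Then
\begin{equation}\label{3.4}
\nu(R_x)\ge\Lambda_s(x)\mu(B_x^s)>\delta\mu(B_x^s)>0.
\end{equation}
Go through the finitely many integer values of $h$ in decreasing order. At each
value, select a maximal family of sets $R_x$ with this value of $h(x)$ that are
disjoint from one another and from those already selected. Let $\U$ be the set of
selected points. It is countable by \eqref{3.4}. Every $R_x$ meets some $R_u$ with
$u\in\U$ and $h(u)\ge h(x)$. Then $B_x^{h(x)}$ meets $B_u$, so $x\in2B_u$. Taking
$z\in Q_x^{h(x)}\cap Q_u^{h(u)}$ and using \eqref{3.1}, we get
\[
\rho_x^{h(x)}(\theta_x,\theta_u)
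\le\rho_x^{h(x)}(\theta_x,\theta_z)+A^2\rho_u^{h(u)}(\theta_z,\theta_u)\le C_1^2\Delta.
\]
This proves (ii).

Let $g\ge0$. The scale $h(u)$ is doubling for $u$, and $t$ is doubling for $z$
whenever $\alpha_t(z)>0$. Hence, by \eqref{3.4} and the disjointness of the $R_u$,
\[
\int\N g\,d\mu\le\sum_{u\in\U}\mu(40B_u)\inf_{B_u}\M g
\le\frac\beta\delta\int\M g(y)\,d\nu(z,y)
\le\frac{\beta^2}\delta\int_G\M(\M g)\,d\mu.
\]
The choice $g=1$ gives the first bound in (iii). The second follows by duality from
the boundedness of $\M$ on $L^{q'}(\mu)$.
\end{proof}

Fix $\eps\in(0,1)$, which will be chosen in terms of $p$. For $n\ge1$, put
\[
m_n\equiv\lceil2^{\eps n}\rceil,\qquad\Delta_n\equiv A^n2^{m_n},
\]
and let $h_n$, $\U_n$ and $\N_n$ be given by Theorem \ref{t3.1} with $\delta=2^{-n}$
and $\Delta=\Delta_n$. Note that $\log_2\Delta_n\ls2^{\eps n}$. Put also
$h_0\equiv-\infty$ and
\[
\sigma\equiv\frac1{2\log_2(64C_\lambda)}\le\frac1{12}.
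\]
It is important that $\sigma$ does not depend on $\eps$.

Our first consequence of Theorem \ref{t3.1} concerns sums of few scales.

\begin{lem}\label{l3.1}
Let $n\ge0$ and $m\ge1$. Let $I$ be a family of scales such that, for all $x\in G$,
\[
I(x)\subset\{s\in J(x):s>h_n(x)\},\qquad\sum_{s\in I(x)}2^{(s-s^*(x))/2}\le m,
\]
and $I(x)=\emptyset$ for $x\notin G$. Then $|L_If|\ls m\M f$ and
$\|L_If\|_2\ls m2^{-\sigma n}\|f\|_2$.
\end{lem}

\begin{proof}
The pointwise bound follows from \eqref{2.5}, and it settles the case $n=0$.
Let $n\ge1$ and $j\equiv\lfloor2\sigma n\rfloor$, so that $j\le n$ and
$(64C_\lambda)^j\le2^n$. By \eqref{2.5}, the scales with $s^*-s>j$ contribute at most
$Cm2^{-j/2}\M f$. At each point at most $m2^{j/2}$ scales remain. It is therefore
enough to prove
\begin{equation}\label{3.5}
\|L_If\|_2\ls2^{-j}\|f\|_2
\end{equation}
when $I(x)=\{s(x)\}$ on a set $E\subset G$, $I$ is empty elsewhere, and the scale
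$s=s(x)$ satisfies $s>h_n(x)$ and $s^*-s\le j$.

The kernel $k(x,z)$ of $L_IL_I^*$ is supported in $E\times E$ and is given by
\[
k(x,z)=\int K_{s(x)}(x,y)\overline{K_{s(z)}(z,y)}\,e^{i(\theta_x-\theta_z)(y)}\,d\mu(y).
\]
Fix $z\in E$, write $t\equiv s(z)$, and consider $x\in E$ with $s(x)\le t$. By
\eqref{2.2}, \eqref{2.3} and Lemma \ref{l2.2} with $\gamma=1/\eps$,
\[
|k(x,z)|\ls\frac{1_{B_z^{t+1}}(x)}{\lambda(z,2^t)}
\big[\log_2\big(2+\rho_x^{s(x)}(\theta_x,\theta_z)\big)\big]^{-1/\eps}.
\]
Let $W_z$ be the set of those $x\in E\cap B_z^{t+1}$ with $s(x)\le t$ and
$\rho_x^{s(x)}(\theta_x,\theta_z)\le2^{m_n}$. For the other points $x$ under
consideration, the last factor is at most $m_n^{-1/\eps}\le2^{-n}$ wherever
$k(x,z)\ne0$. If $x\in W_z$ and $s=s(x)$, then
\[
s^*\in\D(x),\qquad h_n(x)<s^*\le t+j,\qquad
\rho_x^{s^*}(\theta_x,\theta_z)\le A^j2^{m_n}\le\Delta_n.
\]
Theorem \ref{t3.1}(i), applied to $B_z^{t+j+1}$ and $\theta_z$, gives
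\[
\mu(W_z)\ls2^{-n}C_\lambda^j\lambda(z,2^t)\le64^{-j}\lambda(z,2^t).
\]
By H\"older's inequality and \eqref{2.1}, we conclude that
\[
\int_{\{x\in E:\,s(x)\le s(z)\}}|k(x,z)||g(x)|\,d\mu(x)
\ls2^{-n}\M g(z)+4^{-j}\big[\M(|g|^{3/2})(z)\big]^{2/3}.
\]
Multiply by $|g(z)|$ and integrate over $E$. Since $|k|$ is symmetric, this gives
$\|L_I^*g\|_2^2\ls4^{-j}\|g\|_2^2$, which is \eqref{3.5}.
\end{proof}

The second consequence is the estimate for a single tree.

\begin{lem}\label{l3.2}
Let $n\ge0$ and $\theta\in\Theta$. Let $I$ be a family of intervals, equal to
$[a(x),b(x)]$ on a set $E\subset G$ and empty elsewhere. Assume that for $x\in E$,
\[
a(x)\in\D(x),\qquad a(x)>h_n(x),\qquad\rho_x^{a(x)}(\theta_x,\theta)\le1.
\]
Then $\|S_If\|_q^q\ls2^{-n}\|f\|_q^q$ for $1<q<\infty$.
\end{lem}

\begin{proof}
For $n=0$ this is \eqref{2.6}. Let $n\ge1$; by density we may assume
$f\in L^\infty_b(\mu)$. If $x\in E$, $z\in B_x^{a(x)}$ and $s\ge a(x)$, then
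\eqref{2.3} and \eqref{2.1} give
$|K_sf(x)-K_sf(z)|\ls2^{(a(x)-s)\tau}\M f(z)$. Hence, by \eqref{2.4},
\[
|S_If(x)|\le F(z)\equiv2T^\sharp f(z)+C\M f(z),\qquad z\in B_x^{a(x)}.
\]
Let $t>0$ and $E_t\equiv\{|S_If|>t\}$. The balls $B_x^{a(x)}$ with $x\in E_t$ lie in
$\{F>t\}$ and have finitely many different radii. Select a disjoint subfamily
$\{B_i\}$ such that each of these balls meets some $B_i$ of at least the same radius.
Then each $x\in E_t$ belongs, for some $i$, to the set $W$ of Theorem
\ref{t3.1}(i) associated with $2B_i$ and $\theta$. Therefore
\[
\mu(E_t)\le2^{2-n}\sum_i\mu(4B_i)\le2^{2-n}\beta\,\mu(\{F>t\}).
\]
Integrate against $qt^{q-1}\,dt$ and use $\|F\|_q\ls\|f\|_q$.
\end{proof}

\section{Proof of Theorem \ref{t1.1}, Part II}\label{s4}

We first estimate a union of separated trees. Then we show that each level of the
stopping time splits into few such unions and few remaining scales.

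Fix $n\ge1$. For $u\in\U_n$ write $B_u\equiv B_u^{h_n(u)}$. We say that a pair $(x,s)$
\emph{lies under} $u$ if
\[
d(x,u)+2^{s+2}\le2^{h_n(u)+3}.
\]
In this case $B_x^s\subset8B_u$, and $(x,t)$ lies under $u$ for all $t\le s$. The
triangle inequality also gives the following fact:
\begin{equation}\label{4.1}
\text{if $(z,t)$ lies under $u$, $s\le t$ and $B_x^s\cap B_z^t\ne\emptyset$,
then $(x,s-1)$ lies under $u$.}
\end{equation}
Put $N_n\equiv\beta^22^{2n+2}$. By Theorem \ref{t3.1}(iii),
\begin{equation}\label{4.2}
\mu(\{\N_n>N_n\})\le2^{-n-2}\mu(G).
\end{equation}

\begin{defn}\label{d4.1}
Let $I$ be a family of intervals, equal to $[a(x),b(x)]\subset J(x)$ on a set
$E\subset G\cap\{\N_n\le N_n\}$ and empty elsewhere. We call $I$ an
\emph{$n$-forest} if there is a measurable map $x\mapsto u(x)$ from $E$ to $\U_n$
such that the following hold for $x\in E$.
\begin{itemize}
\item[(F1)] $a(x)\in\D(x)$, $a(x)>h_{n-1}(x)$, and $(x,b(x))$ lies under $u(x)$.
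\item[(F2)] $\rho_x^{b(x)}(\theta_x,\theta_{u(x)})\le2^{-n}$.
\item[(F3)] If $v\in u(E)$, $v\ne u(x)$ and $(x,a(x)-1)$ lies under $v$, then
$\rho_x^{a(x)}(\theta_{u(x)},\theta_v)\ge\Delta_n$.
\end{itemize}
\end{defn}

\begin{lem}\label{l4.1}
If $I$ is an $n$-forest, then
\[
\|L_If\|_2\ls2^{-n/2}\|f\|_2,\qquad
\|L_If\|_1\ls\mu(G)^{1/r'}\|f\|_r\quad(1<r<\infty).
\]
\end{lem}

\begin{proof}
In this proof $u$ and $v$ range over $u(E)$. Let $E_v\equiv\{x\in E:u(x)=v\}$, and let
$I_v$ be equal to $I$ on $E_v$ and empty elsewhere. Put
\[
\mathcal Ff\equiv\sum_vS_{I_v}(e^{i\theta_v}f).
\]
The summands have disjoint supports. If $x\in E_v$, $s\in I(x)$ and $y\in B_x^s$,
then (P1), (P2) and (F2) give
\[
\big|e^{i\theta_x(y)}-e^{i(\theta_x-\theta_v)(x)}e^{i\theta_v(y)}\big|
\le\rho_x^s(\theta_x,\theta_v)\le2^{-n-\lfloor(b(x)-s)/D\rfloor}.
\]
Hence $|L_If|\le|\mathcal Ff|+C2^{-n}1_G\M f$, and it suffices to prove both
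estimates for $\mathcal F$. By (F1) and (F2), Lemma \ref{l3.2} applies to each $I_v$,
with $n-1$ in place of $n$.

Let $1<q<r$. By (F1), $S_{I_v}f$ depends only on the values of $f$ in $8B_v$. So
Lemma \ref{l3.2}, H\"older's inequality and Theorem \ref{t3.1}(iii) give
\[
\|\mathcal Ff\|_q^q\ls2^{-n}\int|f|^q\N_n\,d\mu\ls\mu(G)^{1-q/r}\|f\|_r^q.
\]
Since $\mathcal Ff$ vanishes outside $G$, the $L^1$ estimate follows.

For the $L^2$ estimate, let $g\in L^2(\mu)$ and $g_v\equiv g1_{E_v}$. Let
$\phi_{v,s}$, $\Psi_{v,s}$ and $H_v$ be the functions of Lemma \ref{l2.3} for $I_v$
and $g_v$. Put
\[
\Phi_{v,s}\equiv\tfrac12(\Psi_{v,s}+\Psi_{v,s+1})=\tfrac12\phi_{v,s}+\sum_{t>s}\phi_{v,t}.
\]
We have $\mathcal F^*g=\sum_ve^{-i\theta_v}\sum_s\phi_{v,s}$. All sums converge
absolutely, because $\sum_{v,s}|\phi_{v,s}|$ is bounded and has bounded support.
Expanding the square, we obtain
\begin{equation}\label{4.3}
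\|\mathcal F^*g\|_2^2=\sum_v\|S_{I_v}^*g_v\|_2^2
+2\operatorname{Re}\sum_{u\ne v}\sum_s
\int e^{i(\theta_v-\theta_u)}\phi_{u,s}\overline{\Phi_{v,s}}\,d\mu.
\end{equation}
By Lemma \ref{l3.2}, the first sum is at most $C2^{-n}\|g\|_2^2$. Inserting the
definition of $\phi_{u,s}$, we bound the second term by
\begin{equation}\label{4.4}
2\int_E|g(x)|\sum_{v\ne u(x)}\sum_{s\in I(x)}|Z(x,v,s)|\,d\mu(x),
\end{equation}
where
\[
Z(x,v,s)\equiv\int e^{i(\theta_{u(x)}-\theta_v)(y)}K_s(x,y)\Phi_{v,s}(y)\,d\mu(y).
\]

Suppose that $Z(x,v,s)\ne0$ for a term of \eqref{4.4}. Then $B_x^s$ meets some $B_z^t$
with $z\in E_v$, $t\in I(z)$ and $t\ge s$. By (F1) and \eqref{4.1}, $(x,a(x)-1)$ lies
under $v$. Thus $x\in8B_v$, and by (F3) and (P2),
\[
\log_2\rho_x^s(\theta_{u(x)},\theta_v)\ge m_n+\lfloor(s-a(x))/D\rfloor.
\]
By \eqref{2.2}, \eqref{2.3} and Lemma \ref{l2.3}, the function
$K_s(x,\cdot)\Phi_{v,s}$ is $CH_v(x)/\lambda(x,2^s)$ times a function as in
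Lemma \ref{l2.2}. In checking the H\"older condition for $y\in B_x^s$ and
$y'\notin B_x^s$, one uses $K_s(x,y')=0$. Lemma \ref{l2.2} with $\gamma=1+2/\eps$ now
gives
\[
\sum_{s\in I(x)}|Z(x,v,s)|
\ls1_{8B_v}(x)H_v(x)\sum_{j\ge0}(m_n+j)^{-1-2/\eps}
\ls2^{-2n}1_{8B_v}(x)H_v(x).
\]
A point of $E$ lies in at most $N_n$ of the balls $8B_v$. By the Cauchy--Schwarz
inequality, \eqref{4.4} is therefore at most
\[
C2^{-2n}N_n^{1/2}\|g\|_2\Big(\sum_v\|H_v\|_2^2\Big)^{1/2}\ls2^{-n}\|g\|_2^2.
\]
In view of \eqref{4.3}, this proves the lemma.
\end{proof}

Define the family of intervals $J_n$, empty outside $G$, by
\[
J_n(x)\equiv\Big\{s\in J(x):\max_{0\le j<n}h_j(x)<s\le h_n(x)\Big\}.
\]
The next proof isolates one element of a set by random sampling, an idea familiar
from the work of Valiant and Vazirani \cite{vv}.

\begin{lem}\label{l4.2}
There is a Borel set $G_n\subset G$, with $\mu(G\setminus G_n)\le2^{-n-1}\mu(G)$,
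such that
\[
\|1_{G_n}L_{J_n}f\|_2\ls n^22^{(\eps-\sigma)n}\|f\|_2,\qquad
\|1_{G_n}L_{J_n}f\|_1\ls n^22^{\eps n}\mu(G)^{1/r'}\|f\|_r\quad(1<r<\infty).
\]
\end{lem}

\begin{proof}
For $x\in G$ and $s\in J_n(x)$, let
\[
U(x,s)\equiv\{u\in\U_n:(x,s)\text{ lies under }u\text{ and }
\rho_x^s(\theta_x,\theta_u)\le C_1^2\Delta_n\}.
\]
This set is non-empty by Theorem \ref{t3.1}(ii). It has at most $\N_n(x)$ elements,
and it increases as $s$ decreases. So if $\N_n(x)\le N_n$, there are at most $N_n$
different sets $U(x,s)$.

Choose an integer $k_n\ls n$ with $N_n(5/6)^{k_n}\le2^{-n-2}$. For each integer $j$
with $0\le j\le\log_2N_n$, take $k_n$ independent random subsets of $\U_n$, each of
which contains every element independently with probability $\xi_j\equiv2^{-j-1}$.
Let $U\subset\U_n$ have $k$ elements, where $2^j\le k<2^{j+1}$. One such subset meets
$U$ in exactly one point with probability
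\[
k\xi_j(1-\xi_j)^{k-1}\ge\tfrac12(1-\xi_j)^{1/\xi_j-1}\ge\frac1{2e}>\frac16.
\]
Denote all the random subsets by $\V_1,\dots,\V_M$, so that $M\ls n^2$. Let $G_n$ be
the set of $x\in G$ such that $\N_n(x)\le N_n$ and, for every $s\in J_n(x)$, some $\V_i$
meets $U(x,s)$ in exactly one point. A point $x\in G$ with $\N_n(x)\le N_n$ fails to
belong to $G_n$ with probability at most $N_n(5/6)^{k_n}$. By Fubini's theorem and
\eqref{4.2}, we can fix the $\V_i$ so that $\mu(G\setminus G_n)\le2^{-n-1}\mu(G)$.

Let $x\in G_n$. By monotonicity, the sets
\[
\{s\in J_n(x):\#(U(x,s)\cap\V_i)=1\},\qquad1\le i\le M,
\]
are intervals, and they cover $J_n(x)$. Take the largest scale of $J_n(x)$ not yet
assigned, and the first index $i$ whose interval contains it. Assign to $i$ all the
unassigned scales of that interval, and repeat. Each index is used at most once. This
partitions $J_n(x)$ into intervals $J_{n,i}(x)$, some possibly empty, which depend
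measurably on $x$. Put $J_{n,i}(x)\equiv\emptyset$ outside $G_n$.

Fix $i$, and suppose that $J_{n,i}(x)=[a_0,b_0]$. The unique element of
$U(x,s)\cap\V_i$ is the same for all $s\in[a_0,b_0]$; call it $u(x)$. Put
\[
l_n\equiv D\lceil\log_2(2^nC_1^2\Delta_n)\rceil\ls2^{\eps n},\qquad
a(x)\equiv(a_0+1)^*(x),\qquad b(x)\equiv b_0-l_n.
\]
Let $I(x)\equiv[a(x),b(x)]$ if $a(x)\le b(x)$, and let $I(x)$ be empty in all other
cases.

We claim that $I$ is an $n$-forest. Condition (F1) is immediate. Condition (F2) holds
because, by (P2),
\[
\rho_x^{b(x)}(\theta_x,\theta_{u(x)})
\le2^{-l_n/D}\rho_x^{b_0}(\theta_x,\theta_{u(x)})\le2^{-n}.
\]
Let $v$ be as in (F3). Then $v\in\V_i$ and $v\ne u(x)$, so $v\notin U(x,a_0)$. But
$(x,a_0)$ lies under $v$, since $a_0\le a(x)-1$. Hence
$\rho_x^{a_0}(\theta_x,\theta_v)>C_1^2\Delta_n$, and
\[
\rho_x^{a(x)}(\theta_{u(x)},\theta_v)\ge C_1^2\Delta_n-1\ge\Delta_n.
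\]
This proves the claim.

A scale $s\in I'(x)\equiv J_{n,i}(x)\setminus I(x)$ satisfies $s=a_0$, or
$a_0<s<a(x)$, or $b_0-l_n<s\le b_0$. In the second case $s^*(x)=a(x)$. Therefore
\[
\sum_{s\in I'(x)}2^{(s-s^*(x))/2}\le1+\sum_{j\ge1}2^{-j/2}+l_n\ls2^{\eps n}.
\]
Apply Lemma \ref{l4.1} to $I$, and Lemma \ref{l3.1}, with $n-1$ in place of $n$, to $I'$.
The pointwise bound of Lemma \ref{l3.1} gives
$\|L_{I'}f\|_1\ls2^{\eps n}\mu(G)^{1/r'}\|f\|_r$. Summing over the $M\ls n^2$ indices
$i$ proves both estimates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.1}]
For any $\theta\in\Theta$ we have $T^\sharp f\le T^\sharp_\Theta(e^{-i\theta}f)$. So
(ii) implies (i).

Assume (i), and fix $p\in(1,\infty)$. Choose $r\in(1,\infty)$ and $\zeta\in(0,1)$ with
\[
\frac1p=\frac\zeta2+\frac{1-\zeta}r,
\]
and take $\eps\equiv\sigma\zeta/2$. For any data as in Section \ref{s3}, let
$G'\equiv\bigcap_{n\ge1}G_n$. Then $\mu(G')\ge\mu(G)/2$. By Lemma \ref{l4.2} and the
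Cauchy--Schwarz inequality, $1_{G'}L_{J_n}$ maps $L^2(\mu)$ to $L^1(\mu)$ with norm at
most $Cn^22^{(\eps-\sigma)n}\mu(G)^{1/2}$. Interpolating this with the second estimate
of that lemma by the Riesz--Thorin theorem, we get
\begin{equation}\label{4.5}
\|1_{G'}L_{J_n}f\|_1\ls n^22^{-\eps n}\mu(G)^{1/p'}\|f\|_p.
\end{equation}
The sets $J_1(x),J_2(x),\dots$ are disjoint. The scales of $J(x)$ that lie in none of
$J_1(x),\dots,J_n(x)$ all exceed $h_n(x)$. So Lemma \ref{l3.1} gives, for
$f\in L^\infty_b(\mu)$,
\[
\Big\|L_Jf-\sum_{j=1}^nL_{J_j}f\Big\|_2\ls(\#\Sc)\,2^{-\sigma n}\|f\|_2\to0
\qquad(n\to\infty).
\]
We may therefore sum \eqref{4.5} over $n$, and we obtain
\begin{equation}\label{4.6}
\int_{G'}|L_Jf|\,d\mu\ls\mu(G)^{1/p'}\|f\|_p.
\end{equation}

It remains to choose the data. Fix $f\in L^\infty_b(\mu)$. Take a sequence
$\theta^1,\theta^2,\ldots$ in $\Theta$ such that the functions $e^{i\theta^j}f$ are dense
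in $\{e^{i\theta}f:\theta\in\Theta\}$ for the norm of $L^1(\mu)$. For fixed $x$, each
truncation of $K(x,\cdot)$ is bounded. Hence
$T^\sharp_\Theta f=\sup_jT^\sharp(e^{i\theta^j}f)$, and in particular this function is
measurable. By \eqref{2.4},
\begin{equation}\label{4.7}
T^\sharp_\Theta f\le\lim_{k\to\infty}\mathcal C_kf+C\M f,\qquad
\mathcal C_kf\equiv\max_{j\le k}\ \max_{-k\le a\le b\le k}
\Big|\sum_{s=a}^bK_s(e^{i\theta^j}f)\Big|.
\end{equation}
Given $t>0$, $x_0\in\X$ and positive integers $k\le R$, put
\[
G\equiv\{x\in B(x_0,R)\cap\supp\mu:\ \mathcal C_kf(x)>t,\ k^*(x)\le R\},\qquad
\Sc\equiv[-k,R].
\]
For $x\in G$, let $\theta_x$ and $J(x)$ be the first phase and interval, in some fixed
order, that attain the maximum in $\mathcal C_kf(x)$. Then $|L_Jf|>t$ on $G$. If
$\mu(G)>0$, then \eqref{4.6} gives $t\mu(G)\ls\mu(G)^{1/p'}\|f\|_p$. In every case,
$\mu(G)\ls t^{-p}\|f\|_p^p$.

Let $R\to\infty$, using Lemma \ref{l2.1}, and then let $k\to\infty$. By \eqref{4.7},
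the sublinear operator $T^\sharp_\Theta$ is of weak type $(p,p)$. Since
$p\in(1,\infty)$ was arbitrary, the Marcinkiewicz interpolation theorem gives (ii).
\end{proof}

\section{Proof of Corollaries \ref{c1.1} and \ref{c1.2}}\label{s5}

\begin{proof}[Proof of Corollary \ref{c1.1}]
In both settings, the $L^2(\mu)$ boundedness of $T$ implies that $T^\sharp$ is bounded
on $L^p(\mu)$ for all $p\in(1,\infty)$. For $\lambda(x,r)=C_0r^\kappa$ on a separable
metric space this is \cite[Theorem 1.1]{ntv}. For a non-atomic upper doubling measure
on a geometrically doubling space it is \cite[Corollary 1.1(i)]{hlyy}. Now apply
Theorem \ref{t1.1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1.2}]
We may assume $\mu\ne0$. Then $\pi$ is onto, so $P\circ\pi$ determines $P$. Let
$\rho_{x,r}(P\circ\pi,Q\circ\pi)$ be the oscillation of $P-Q$ on the Euclidean ball
$B(\pi(x),r)$. Since $\pi$ is $1$-Lipschitz, (P1) and the first part of (P2) hold. All
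norms on the space of polynomials of degree at most $m$ modulo constants are
equivalent. So this oscillation is comparable to
\[
\sum_{1\le|\alpha|\le m}r^{|\alpha|}|\partial^\alpha(P-Q)(\pi(x))|,
\]
with constants depending only on $k$ and $m$. This gives the rest of (P2).

For (P3) we use the van der Corput estimate of \cite[Proposition 2.1]{sw}. If
$P(z)=\sum_{1\le|\alpha|\le m}c_\alpha z^\alpha$ is real and $\psi$ is a $C^1$ function
on the unit ball of $\R^k$, then
\[
\Big|\int_{|z|<1}e^{iP}\psi\,dz\Big|
\le C(k,m)\Big(\sum_\alpha|c_\alpha|\Big)^{-1/m}\sup(|\psi|+|\nabla\psi|).
\]
By mollification this extends to Lipschitz $\psi$. Let $L\ge1$ bound the Lipschitz
constants of the $\Gamma_\omega$. Let $\varphi$ vanish outside $B(x,r)$, with
$\sup|\varphi|+r\operatorname{Lip}\varphi\le1$, and write
$\rho\equiv\rho_{x,r}(P\circ\pi,Q\circ\pi)$. The function $\varphi\circ\Gamma_\omega$
vanishes outside $B(\pi(x),r)$. After rescaling, we obtain
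\[
\Big|\int_{\R^k}e^{i(P-Q)(z)}\varphi(\Gamma_\omega(z))\,dz\Big|
\le C(k,m,L)\,r^k(1+\rho)^{-1/m}.
\]
This integral is zero unless $\Gamma_\omega(z_0)\in B(x,r)$ for some $z_0$. In that
case $\Gamma_\omega$ maps $B(z_0,r/L)$ into $B(x,2r)$, so that
$r^k\le C(k,L)\,|\Gamma_\omega^{-1}(B(x,2r))|$. Integrating over $\omega$ gives
\[
\Big|\int e^{i(P-Q)\circ\pi}\varphi\,d\mu\Big|
\le C(k,m,L)\,\mu(B(x,2r))\,(1+\rho)^{-1/m}.
\]
By \eqref{1.2}, this implies (P3). Thus $\Theta$ is admissible, and the remaining
assertion follows from Theorem \ref{t1.1} and Corollary \ref{c1.1}.
\end{proof}

\begin{rem}\label{r5.1}
Let $0<\kappa<l$, and let $\nu$ be any Borel measure on $\R^l$ with
$\nu(B(y,r))\le r^\kappa(1+|\log r|)^{-2/3}$ for all $y$ and $r$. Let $\mu$ be the
product of Lebesgue measure on $\R^k$ and $\nu$. It need not be doubling. We have
$\mu(B(x,r))\le Cr^{k+\kappa}$ and
\[
\sup_x\int_0^\infty\Big[\frac{\mu(B(x,r))}{r^{k+\kappa}}\Big]^2\frac{dr}r<\infty.
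\]
By the criterion of Mateu, Prat and Verdera \cite{mpv}, in the form of
\cite[Theorem B]{jnt}, this bound implies that the Riesz transform with kernel
$(x-y)/|x-y|^{k+\kappa+1}$ is bounded on $L^2(\mu)$. By Corollary \ref{c1.2}, its
maximal modulation by polynomials of bounded degree in the first $k$ variables is
bounded on $L^p(\mu)$ for all $p\in(1,\infty)$.
\end{rem}

\begin{rem}\label{r5.2}
Theorem \ref{t1.1} fails without (P3), even for the Hilbert transform and Lebesgue
measure. Let $c_1,c_2,\ldots\in(0,1/2)$ be linearly independent over the rationals.
Let $c$ be a $1$-Lipschitz function on $\R$ equal to $c_j$ on
$Y_j\equiv\{y:j\le y\le j+1/2\}$. The phases $\xi c$, $\xi\in\R$, satisfy (P1) and (P2)
with $\rho_{x,r}(\xi c,\xi'c)=r|\xi-\xi'|$. By Kronecker's theorem, the vectors
$(e^{i\xi c_j})_{j\le N}$ are dense in the $N$-dimensional torus. So if $f$ is the
characteristic function of $Y_1\cup\dots\cup Y_N$ and $N$ is large, then
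\[
T^\sharp_\Theta f(x)\ge\sum_{j=1}^N\int_{Y_j\cap\{|x-y|>1\}}\frac{dy}{|x-y|}
\gtrsim\log N,\qquad1\le x\le N.
\]
Hence $T^\sharp_\Theta$ is bounded on no $L^p(\R)$.
\end{rem}

\end{document}
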